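\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\G}{\mathcal{G}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\sm}{\smallsetminus}

\begin{document}

\title{Reducibility of Heegaard splittings is PSPACE-hard}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We associate to a system of coupled switches a Heegaard splitting of a closed graph manifold, which is reducible exactly when a given switch can be thrown. It follows that deciding reducibility of Heegaard splittings, and hence computing their Hempel distance, is PSPACE-hard.
\end{abstract}

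\maketitle

\section{Introduction}

The subject of this paper is the cost of computing the distance of a Heegaard splitting. We show that it is high even if one only asks whether the distance is zero:

\medskip
\noindent{\bf Theorem \ref{hard}.}
{\it It is PSPACE-hard to decide whether a given Heegaard splitting $M=V\cup_\Sigma W$ of a closed orientable $3$-manifold is reducible. This remains true if $M$ is known to be an irreducible graph manifold and the splitting is known to satisfy $d(V,W)\le 1$.}
\medskip

The input is a triangulation of $M$ which contains $\Sigma$ as a subcomplex, and hardness refers to polynomial time many-one reductions. The distance $d(V,W)$, introduced by Hempel \cite{He}, is the distance in the curve complex of $\Sigma$ between the curves which bound disks in $V$ and those which bound disks in $W$. The splitting is {\it reducible} if $d(V,W)=0$.

Lustig and Moriah \cite{LM} bound the distance from below by a criterion, in terms of towers of train tracks, which can be checked on a Heegaard diagram. Masur and Schleimer \cite{MS} compute the distance up to an error that depends on the genus, and they single out the recognition of reducible splittings as a long-standing open problem. Colding, Gabai and Ketover \cite{CGK} solve that problem for non-Haken hyperbolic manifolds. We know of no earlier lower bound for its complexity. Theorem \ref{hard} shows that, unless $\mathrm{NP}=\mathrm{PSPACE}$, no criterion with short certificates can recognize all irreducible splittings, or all reducible ones (Corollary \ref{certificates}).

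Theorem \ref{hard} is deduced from the following simulation result.

\medskip
\noindent{\bf Theorem \ref{simulation}.}
{\it Let $\mathcal S$ be a switch system with target $w$, and let $x$ be a complete configuration in which $w$ is off. The Heegaard surface $\Sigma(x)$ of the graph manifold $M(\mathcal S)$ is reducible if and only if $w$ can be thrown, starting from $x$.}
\medskip

Switch systems are defined in Section \ref{switches}, and $M(\mathcal S)$ and $\Sigma(x)$ in Section \ref{splittings}. The manifold is glued from copies of three blocks, and each switch is a {\it token}: a spine of one of the gluing tori, which forms part of the spine of a handlebody.

The difficulty is that no trivial handle is available to move the tokens, since a splitting which has one is already reducible. We use a block through which a token passes by an isotopy of $\Sigma$, provided that a third boundary torus of the block is reached without the help of that token. To show that no other isotopies matter we use Bachman's barrier surfaces \cite{Ba2}, which are recalled in Section \ref{barriers}, and a count of handles.

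\section{Generalized Heegaard splittings and barrier tori}\label{barriers}

In this section $M$ is closed, connected, orientable and irreducible. Throughout the paper homology has coefficients in $\mathbb Z/2$. Generalized Heegaard splittings are due to Scharlemann and Thompson \cite{ST}, and amalgamation to Schultens \cite{Sc}. We follow the conventions of \cite{Ba1, Ba2}.

\begin{definition}
A {\it generalized Heegaard splitting} (GHS) $\G$ of $M$ consists of disjoint, closed, connected, transversely oriented surfaces of positive genus, called {\it thin levels}, and of a Heegaard splitting $V_P\cup W_P$ of each of the {\it pieces} $P$ into which they cut $M$. The levels which point into $P$ are called {\it incoming} and form $\partial_-V_P$. The others are {\it outgoing} and form $\partial_-W_P$.

A level $c$ {\it precedes} $c'$, written $c\prec c'$, if there is a chain $c=c_0,\dots,c_k=c'$ with $k\ge1$ in which $c_{i-1}$ is incoming and $c_i$ is outgoing for the same piece. We require that no level precedes itself.
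\end{definition}

Choose a base point on each thin level. In each piece choose a connected graph which meets $\partial_-V_P$ in the base points and forms with $\partial_-V_P$ a spine of $V_P$. Join this graph to the base point of each outgoing level by an arc which is vertical in $W_P$. Let $\Gamma$ be the union of all these graphs and arcs. The boundary of a regular neighborhood of $\Gamma$ is a Heegaard surface of $M$, the {\it amalgamation} of $\G$, and up to isotopy it does not depend on the choices. Its genus $b_1(\Gamma)$ is the {\it genus} of $\G$.

The same construction applies to a connected union $N$ of pieces. We call $e(N)=b_1(\Gamma\cap N)$ the {\it excess} of $N$.

\begin{lemma}\label{count}
Assume that the incoming boundary of $N$ consists of $i$ tori. Then $N$ has a Heegaard splitting of genus $i+e(N)$ which separates the incoming from the outgoing boundary. The group $H_1(N)$ is generated by the classes in the incoming boundary and by the loops in $\Gamma\cap N$, and $N$ has at most $i+e(N)$ outgoing boundary components.
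\end{lemma}

\begin{proof}
In the amalgamated splitting of $N$, one compression body is a neighborhood of the union of $\Gamma\cap N$ with the incoming boundary. It has genus $i+e(N)$, and it carries $H_1(N)$. The other one has the outgoing levels as its negative boundary, and each of these has positive genus.
\end{proof}

If the Heegaard surface of a piece has disjoint compressing disks on opposite sides, one subdivides the piece by compressing along one of them, along the other, and along both. After spheres and trivial products have been discarded, the result is a new GHS $\G'$, called a {\it weak reduction} of $\G$. A GHS which has no weak reduction is {\it strongly irreducible}.

\begin{remark}\label{facts}
We use the following standard properties, see \cite{Ba1, Ba2}.

\smallskip\noindent
(a) Weak reduction does not raise the genus, and a stabilized Heegaard splitting has a weak reduction which lowers it. Every GHS is obtained from its amalgamation by weak reductions which preserve the genus. Every sequence of weak reductions terminates.

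\smallskip\noindent
(b) The incompressible thin levels of $\G$ survive in $\G'$, with their transverse orientations, and the change takes place in only one of the submanifolds into which they cut $M$. If one of them precedes another in $\G'$, then it does so in $\G$. Indeed, subdividing a piece or absorbing a trivial one creates no new chains between the surviving levels.
\end{remark}

A {\it sequence of GHSs} is a finite sequence in which, of any two neighbors, one is a weak reduction of the other. An incompressible surface $F\subset M$ is a {\it $g$-barrier} if every incompressible, strongly irreducible or critical surface of genus at most $g$ can be isotoped off $F$. We do not need the definition of a critical surface, since barriers enter only through the next theorem.

\begin{theorem}[Bachman \cite{Ba2}]\label{bachman}
There is a constant $\kappa$ for which the following hold.

\smallskip\noindent
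{\rm (a)} Let $F\subset M$ be an incompressible torus such that no component of $M\sm N(F)$ is an $I$-bundle. Assume that $M\sm N(F)$ contains disjoint essential annuli $Q_1,Q_2$, where $\partial Q_i$ lies on the $i$-th copy of $F$. If the slopes of $\partial Q_1$ and $\partial Q_2$ have distance at least $\kappa g$ in the Farey graph of $F$, then $F$ is a $g$-barrier.

\smallskip\noindent
{\rm (b)} Assume that two strongly irreducible GHSs of $M$ are joined by a sequence of GHSs of genus at most $g$. Then they are joined by such a sequence in which every $g$-barrier is isotopic to a thin level of every term.
\end{theorem}

Part (a) is the barrier theorem of \cite[\S5]{Ba2}. Its constant depends only on $\chi(Q)$, where $Q$ is an essential surface of maximal Euler characteristic which meets both copies of $F$. Here $Q=Q_1\cup Q_2$ and $\chi(Q)=0$. Part (b) is \cite[Lemmas 9.3, 9.5 and 9.6]{Ba2}.

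\section{Switch systems}\label{switches}

This section is combinatorial. It isolates a PSPACE-hard game whose rules are those which our tokens will obey.

\begin{definition}
A {\it switch system} $\mathcal S$ consists of a finite set of {\it switches}, one of which is the {\it target} $w$. Each switch $v$ has two {\it literals}, $v$ (``on'') and $\bar v$ (``off''), and two {\it guards}, which are non-empty sets of literals. The two guards may be equal.

We require that the literal $w$ occurs in no guard, and that the graph which joins each switch to the switches occurring in its guards is connected.
\end{definition}

The {\it closure} $\cl(Z)$ of a set $Z$ of literals is the smallest set containing $Z$ with the following property: if it contains a literal of $v$ and one of the guards of $v$, then it contains both literals of $v$.

\begin{definition}
A {\it configuration} $x$ is a set which contains exactly one literal $x_v$ of each switch $v$. We write $x-v$ for $x\sm\{x_v\}$. A {\it move} replaces $x_v$ by the opposite literal, and it is allowed if one of the guards of $v$ is contained in $\cl(x-v)$.

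The configuration $x$ is {\it complete} if $\cl(x)$ contains all literals. We say that $w$ {\it can be thrown} if some sequence of moves leads from $x$ to a configuration in which $w$ is on.
\end{definition}

Moves are reversible. They do not change $\cl(x)$, and so they preserve completeness.

\begin{proposition}\label{game}
Given a switch system and a complete configuration in which $w$ is off, it is PSPACE-hard to decide whether $w$ can be thrown.
\end{proposition}

\begin{proof}
Let $\varphi$ be a $3$-CNF formula in the variables $u_1,\dots,u_n$, with solutions $s$ and $t$. By \cite[Lemma 3.6]{GKMP} it is PSPACE-hard to decide whether $s$ can be changed into $t$, one variable at a time, through solutions of $\varphi$. We may discard tautologies, substitute the values forced by unit clauses, and drop the variables which do not occur. Thus we assume that each clause involves two or three distinct variables, and that each variable occurs.

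The switches are the variables $u_j$, a {\it lock} $L_j$ for each $j$, a {\it helper} $h_{j,C}$ for each clause $C$ which involves $u_j$, and $w$. Their guards are as follows.
\begin{enumerate}
\item The guards of $L_j$ are $O_j\cup\{u_j\}$ and $O_j\cup\{\bar u_j\}$, where $O_j$ consists of $\bar w$, all $\bar L_i$ with $i\ne j$, and all $\bar h_{j,C}$.
\item The guards of $h_{j,C}$ are $\{L_j,\ell\}$ and $\{L_j,\ell'\}$. Here $\ell,\ell'$ are the literals of $C$ in variables other than $u_j$, with $\ell=\ell'$ if there is only one.
\item The first guard of $u_j$ consists of all $h_{j,C}$. The second one is the set $U$ of all literals of all locks.
\item Both guards of $w$ consist of the literals of $t$ and all $\bar L_i$.
\end{enumerate}
In the initial configuration $x$ the variables have the values $s$ and all other switches are off. Its closure contains both literals of every lock. Hence it contains both literals of every variable, and then those of every helper and of $w$. So $x$ is complete.

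If two solutions differ only in $u_j$, then every clause which involves $u_j$ is satisfied by another literal. We pass between them by turning on $L_j$ and then the $h_{j,C}$, reversing $u_j$, and turning off the $h_{j,C}$ and then $L_j$. Hence $w$ can be thrown if $s$ is connected to $t$.

For the converse, call a configuration {\it good} if $w$ is off, the variables satisfy $\varphi$, at most one lock is on, and every helper which is on has one of its guards contained in the configuration. Consider an allowed move of a switch $v$ from a good configuration $y$, and put $Z=\cl(y-v)$. Say that a switch {\it spreads} if $Z$ contains both of its literals.

By (1), the lock $L_i$ cannot spread if $v$ is $w$, a lock, $u_i$, or one of the $h_{i,C}$. So some lock does not spread, and $U\not\subset Z$. It follows that
\begin{itemize}
\item[$(*)$] if $L_i$ is off in $y$ and does not spread, then neither $u_i$ nor any $h_{i,C}$ spreads.
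\end{itemize}

If $v=w$, then no lock spreads, and by (4) all locks are off. By $(*)$ no variable spreads, so the variables have the values $t$.

If $v=L_j$, then no lock spreads, and neither do the $h_{j,C}$, as $L_j\notin Z$. By (1) the other locks and the $h_{j,C}$ are off in $y$. Hence the new configuration is good.

Finally let $v$ be $u_j$ or a helper $h_{j,C}$, so that $L_j$ does not spread. By (2), (3) and goodness, the move is allowed only if $L_j$ is on. Then $\bar L_j\notin Z$, so the other locks are off and do not spread. By $(*)$ no variable other than $u_j$ spreads. If $v=h_{j,C}$, it follows that one of its guards is contained in $y$. If $v=u_j$, then each $h_{j,C}$ is on or spreads, and in either case $C$ is satisfied by a literal in another variable. In both cases the new configuration is good.

Thus until $w$ is thrown the variables move through solutions of $\varphi$, and $w$ can be thrown only when they have reached $t$.
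\end{proof}

\section{Heegaard splittings}\label{splittings}

We first describe the blocks. Let $T$ be a torus, and let $\alpha$ be an essential simple closed curve on the middle level $T_{1/2}$ of $T\times[0,1]$. Let $K$ be the $(2,1)$-cable of $\alpha$. It bounds a M\"obius band with core $\alpha$, and it has a diagram on $T$ with one crossing.

We place $K$ so that $T_{1/2}$ meets it in two points $p,q$ and cuts it into a lower arc $a_0$ and an upper arc $a_1$, each with one critical point of the height. Let $K'\subset T_{1/2}$ be a small circle around $q$.

\begin{definition}
A {\it gate} is a copy of $(T\times[0,1])\sm N(K)$, a {\it tap} is a copy of $(T\times[0,1])\sm N(K\cup K')$, and an {\it end} is a copy of the trefoil knot exterior. These are the {\it blocks}, and their boundary tori are their {\it faces}.

The {\it main faces} of a gate or tap are $T_0=T\times\{0\}$ and $T_1=T\times\{1\}$. Its {\it side faces} are the {\it inlet} $\partial N(K)$ and, for a tap, the {\it outlet} $\partial N(K')$.
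\end{definition}

Let $P$ be a pair-of-pants. A gate is the union of $P\times S^1$ and a cable space, and a tap is obtained from a gate by attaching another copy of $P\times S^1$. So the blocks are irreducible graph manifolds with incompressible boundary, and none is an $I$-bundle. Each face lies in a Seifert piece, which contains an essential vertical annulus with both boundary curves on that face. We call the slope of these curves the {\it fiber slope} of the face.

\begin{remark}\label{homology}
Let $Y$ be a gate or a tap. Under $H_1(Y)\to H_1(T\times[0,1])=(\mathbb Z/2)^2$ each main face maps isomorphically and the side faces map to zero, since $K$ and $K'$ are null-homologous mod $2$.

The two main faces do not generate $H_1(Y)$. Indeed, the intersection number with the M\"obius band vanishes on them, but not on the meridian of $K$.
\end{remark}

The product $T\times[0,1]$ has a genus two splitting in which one side is a neighborhood of a figure-eight spine $\theta$ of $T_{1/2}$. Taken with both boundary tori outgoing, we call it a {\it source}. Its graph is the union of $\theta$ and a vertical arc, and its excess is $2$. Taken with both tori incoming, we call it a {\it sink}. Its graph is a vertical arc, and its excess is $0$.

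In an end, let $\delta$ be a horizontal arc from the boundary to an exceptional fiber $f$. The boundary, $\delta$ and $f$ form a spine of a genus two splitting. This splitting has excess $1$ if the face is incoming and excess $2$ if it is outgoing.

The next lemma says that a token can pass through a gate or a tap once the inlet has been reached.

\begin{lemma}\label{pass}
Let $Y$ be a gate or a tap.

\smallskip\noindent
{\rm (a)} For $i=0,1$ there is a splitting of $Y$ of excess $0$ whose incoming faces are $T_i$ and the inlet. The graph $\Gamma\cap Y$ can be chosen to be the same for both values of $i$.

\smallskip\noindent
{\rm (b)} Amalgamate the $i$-th splitting with a source attached to $T_i$. The two splittings of $Y$ obtained for $i=0,1$ are isotopic.
\end{lemma}

\begin{proof}
(a) Let $\tau_i$ be the vertical arc from $T_i$ to the critical point of $a_i$. Slide $K'$ slightly up along $a_1$. A neighborhood of $T_0\cup\tau_0\cup K$ is isotopic to $(T\times[0,\frac12])\cup N(a_1)$. Its complement is a collar of $T_1$ with one $1$-handle, whose co-core is the bridge disk of $a_1$. The circle $K'$ is a core of this handle, so the complement remains a compression body when $N(K')$ is removed. This gives the splitting for $i=0$.

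For the vertical arcs we may take $\tau_1$ and, in a tap, a short radial arc from $K'$ to $K$. The case $i=1$ is symmetric. In both cases the graph consists of $\tau_0$, $\tau_1$ and, in a tap, the radial arc, with their ends slid along the inlet to its base point.

(b) For $i=0$ the amalgamated splitting is given by a neighborhood of $K\cup\tau_0\cup\theta$, where $\theta$ is a spine of a low level torus, based on $\tau_0$. Any two such spines have isotopic neighborhoods.

Choose the product structure below $T_{1/2}$ so that $a_0$ is a U-shaped arc lying over an embedded arc $\beta\subset T$ from $p$ to $q$. Choose $\theta$ to meet $\beta$ only in $p$. Slide the end of $\tau_0$ along $a_0$ to $p$, and raise $\theta$ to $T_{1/2}$. It becomes a spine of $T_{1/2}\sm D$, where $D$ is a disk around $q$ which contains $K'$ in its interior. Hence our neighborhood is isotopic to $N(K)\cup N(T_{1/2}\sm D)$, in the complement of $K'$. This description is symmetric in $i$.
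\end{proof}

We now build the manifold $M=M(\mathcal S)$ of a switch system $\mathcal S$. The gluing tori will also be called faces.

\begin{enumerate}
\item For each switch $v$ form a circular chain of gates and taps, glued along main faces. This is the {\it track} of $v$. It contains two gates, one for each guard of $v$, which divide it into two {\it segments}, labeled by the two literals of $v$. The segment labeled $\ell$ contains one tap for each occurrence of $\ell$ in a guard. A segment without taps is a single face.

\item The segment labeled $w$ is a single face. Cut the track of $w$ open there and attach two ends, called {\it stops}. Both new faces keep the label $w$.

\item For each guard $\{\ell_1,\dots,\ell_r\}$ form a {\it wire}: a chain of $r$ gates, glued along main faces. Attach an end to its first face, and glue its last face to the inlet of the track gate which belongs to this guard. Glue the inlet of its $i$-th gate to the outlet of the tap which belongs to this occurrence of $\ell_i$.

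\item Attach an end to the inlet of every tap.
\end{enumerate}

The ends in (3) and (4) are called {\it batteries}. Every face which is not a main face of a track has a {\it forward} direction: away from a battery, along a wire towards its last face, or from an outlet to an inlet.

We glue so that $M$ is orientable. It is then a closed, connected, irreducible graph manifold, and its faces are incompressible and pairwise non-parallel. Let $b$ be the first Betti number of the graph dual to the faces, and put
$$g=b+2\,\#\{\text{batteries}\}+2\,\#\{\text{switches}\}+2 .$$
This number does not depend on the gluing maps. We choose these so that on every face the two fiber slopes have Farey distance at least $\kappa g$. By Theorem \ref{bachman}(a), every face is a $g$-barrier.

\medskip

Let $x$ be a complete configuration in which $w$ is off. For each switch $v$ choose a face in the segment $x_v$ and insert a source there, the {\it token} of $v$. We extend this to a GHS $\G(x)$.

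Start with the tokens and the batteries, all with outgoing boundary. Call a face {\it supplied} once it is outgoing for a piece which has been added. Whenever the inlet and a main face of a gate or tap are supplied, we may add this block, split as in Lemma \ref{pass}(a). We may add a stop, with incoming boundary, when its face is supplied. If a face gets supplied from both sides, we insert a sink.

Suppose that this process is run with only some of the tokens, which lie in the segments $Z\subset x$. By the definition of the wires, it supplies every segment in $\cl(Z)$ and the last face of the wire of every guard contained in $\cl(Z)$. As $x$ is complete, the process with all tokens exhausts $M$, in whatever order it is run.

By Lemma \ref{pass}(a) the graph $\Gamma$ does not depend on this order. It consists of a fixed graph in each block and a figure-eight on the face of each token. Its first Betti number is $g$. We denote the amalgamation by $\Sigma(x)$.

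\begin{lemma}\label{yes}
Up to isotopy, $\Sigma(x)$ does not depend on the faces chosen for the tokens. If $w$ can be thrown, starting from $x$, then $\Sigma(x)$ is stabilized.
\end{lemma}

\begin{proof}
Let the token of $v$ lie on a main face of a block $Y$, and assume that the inlet of $Y$ can be supplied without this token. Run the process until that has happened, then add the token and $Y$, and then the rest. By Lemma \ref{pass}(b) we may move the token to the other main face of $Y$ without changing the amalgamation.

The assumption always holds if $Y$ is a tap. It holds for a gate if its guard is contained in $\cl(x-v)$. This proves the first statement, and shows that allowed moves are realized by isotopies.

When $w$ is thrown, its token $\theta$ arrives on the face of a stop. Choose one loop of $\theta$ to be a fiber of the stop. The vertical annulus over $\delta$ joins this loop to $\partial N(f)$. The part of this annulus outside $N(\Gamma)$ is a disk, which runs exactly once along that loop. Hence the splitting is stabilized.
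\end{proof}

The rest of this section proves the converse. Call a GHS {\it adapted} if every face is isotopic to a thin level, and call the thin levels which are isotopic to faces {\it walls}. After an isotopy the walls form a stack of parallel copies of each face.

The walls cut $M$ into {\it regions}: one copy of each block, and some products $T\times[0,1]$. We regard both walls of a product region as main walls. Since $\Gamma$ meets each region in a connected graph and each wall in a point,
\begin{equation}\label{genus}
\operatorname{genus}(\G)=b+\sum_R e(R),
\end{equation}
where the sum runs over all regions. The {\it walls of a track} are the copies of its main faces. The {\it regions of a track} are its gates, its taps, and the products between its walls over a common face.

\begin{lemma}\label{rules}
Let $R$ be a region of an adapted GHS.
\begin{enumerate}
\item If $R$ is an end, then $e(R)\ge1$, and $e(R)\ge2$ if its wall is outgoing.

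\item Let $R$ be a gate, a tap or a product, with an outgoing main wall which is not preceded by an incoming main wall of $R$. Then $e(R)\ge2$. If $e(R)=2$ and $R$ is not a product, then $R$ has an incoming side wall.

\item If $R$ is a gate or a tap with $e(R)=0$, then $R$ has an incoming side wall, and each outgoing wall is preceded by at least two incoming walls of $R$.

\item If $R$ is a gate with $e(R)\le2$, then at most one of its main walls is outgoing and not preceded by the side wall.

\item If both stops have excess $1$, then each track has a region of excess at least $2$ with an outgoing main wall which is preceded by no wall of that track.
\end{enumerate}
\end{lemma}

\begin{proof}
Statement (1) follows from Lemma \ref{count}, since an end is neither a product nor a solid torus.

For an outgoing wall $c$ of $R$, let $R(c)$ be the union of the pieces of $R$ from which a chain inside $R$ leads to $c$. It is connected, and $e(R(c))\le e(R)$. Its incoming boundary consists of incoming walls of $R$ which precede $c$.

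(2) Let $c$ be the given wall. The map $H_1(R(c))\to H_1(T\times[0,1])$ is onto, and it kills the incoming boundary by Remark \ref{homology}. So $e(R(c))\ge2$.

Assume now that $e(R)=2$ and that no side wall is incoming. Then $H_1(R(c))$ is generated by two loops of $\Gamma$, and these account for all loops of $\Gamma\cap R$. Their span in $H_1(R)$ contains the two-dimensional image of $H_1(c)$, so it equals this image. Hence the main walls generate $H_1(R)$. For a gate or tap this contradicts Remark \ref{homology}.

(3) The first claim follows from Lemma \ref{count} and Remark \ref{homology}. For the second, $R(c)$ has excess $0$ and has the outgoing wall $c$, so by Lemma \ref{count} it has an incoming wall $c'$. If $c'$ were the only one, the same lemma would give $\partial R(c)=c\cup c'$. Then $R(c)=R$, but $R$ has at least three walls.

(4) Suppose that both main walls $c_0,c_1$ have this property. Then $R(c_0)$ and $R(c_1)$ have no incoming boundary, and each has excess at least $2$. So they are not disjoint, and their union $N$ is connected, with $e(N)\le 2$ and no incoming boundary. Lemma \ref{count} gives $\partial N=c_0\cup c_1$, which is again impossible.

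(5) Take a wall which is minimal for $\prec$ among the walls of the track. By (1) it is not outgoing for a stop. So it is outgoing for a region of the track, and (2) applies.
\end{proof}

\begin{remark}\label{stack}
Consider consecutive product regions of excess $0$ in a stack, and assume that the last wall is outgoing. By Lemma \ref{rules}(2), all of their walls point in this direction, and each precedes the next.
\end{remark}

\begin{definition}
An adapted GHS is {\it standard} if every battery has excess $2$, both stops have excess $1$, exactly one region of each track has excess $2$, and all other regions have excess $0$. The distinguished region of the track of $v$ is the {\it token region} of $v$.
\end{definition}

By \eqref{genus} a standard GHS has genus $g$. The GHS $\G(x)$ is standard.

\begin{lemma}\label{forward}
In a standard GHS all walls which do not belong to a track point forward.
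\end{lemma}

\begin{proof}
By Lemma \ref{rules}(2), (3) and (5), every gate and every tap has an incoming side wall. So the inlet of every gate is incoming, and by Remark \ref{stack} the whole stack over this inlet points forward.

It follows that the outlet of every tap is outgoing. Hence its inlet is incoming, and the stack between the tap and its battery points forward. It also follows that the last gate of each wire has an outgoing forward main wall. By Lemma \ref{rules}(3) its other main wall is incoming. Continue in this way along the wire, back to its battery.
\end{proof}

\begin{definition}
Let $\G$ be standard. If the token region of $v$ is a gate, an {\it anchor} of $v$ is an outgoing main wall of this gate which is not preceded by its inlet. By Lemma \ref{rules}(4) there is at most one anchor.

We say that $\G$ {\it represents} the configuration $y$ if the following holds for every switch $v$. If the token region is a tap or a product, then it lies in the segment $y_v$. If it is a gate with an anchor, then the anchor lies in the segment $y_v$. If it is a gate without an anchor, there is no condition on $y_v$.
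\end{definition}

Every standard GHS represents at least one configuration, and $\G(x)$ represents only $x$.

\begin{lemma}\label{connected}
Any two configurations represented by a standard GHS are connected by allowed moves.
\end{lemma}

\begin{proof}
Let $y$ be represented. For a wall $c$, let $y[c]$ be the set of those $y_v$ for which the token region of $v$ either is not a gate, or has an outgoing wall which equals or precedes $c$. This set can only grow along $\prec$.

We attach to each wall $c$ a set $\Lambda(c)$ of literals. For a wall of a track, or a wall over the outlet of a tap, it consists of the label of the corresponding segment. For a wall which follows the $i$-th gate of the wire of $\{\ell_1,\dots,\ell_r\}$ it is $\{\ell_1,\dots,\ell_i\}$. For the walls over the face of a battery it is empty. We claim that
\begin{equation}\label{derive}
\Lambda(c)\subset\cl(y[c]).
\end{equation}

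We use induction along $\prec$. Let $R$ be the region for which $c$ is outgoing. It is not a stop, and if it is a battery there is nothing to prove.

Assume that $e(R)=0$. If $R$ is a product, then $c$ is preceded by its other wall. If $R$ is a tap, then its outlet is outgoing by Lemma \ref{forward}, so $c$ is preceded by a main wall of $R$ by Lemma \ref{rules}(3). In both cases the earlier wall has the same set $\Lambda$.

If $R$ is a gate with $e(R)=0$, then $c$ is a main wall, and it is preceded by both other walls. On a wire this adds the next literal $\ell_i$ to $\Lambda$. On the track of $v$ it shows that $\cl(y[c])$ contains a literal of $v$ and a guard of $v$, and hence both literals of $v$.

Now let $R$ be the token region of $v$, so that $y_v\in y[c]$. If $R$ is a tap or a product, or if $c$ is an anchor, then $\Lambda(c)=\{y_v\}$. Otherwise $R$ is a gate whose inlet precedes $c$. Then $\cl(y[c])$ contains a guard of $v$, and hence both literals of $v$. This proves \eqref{derive}.

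Two represented configurations differ only at switches $v$ whose token region is a gate without an anchor. The inlet $s$ of such a gate precedes all of its outgoing walls, so none of these precedes $s$. Thus $y[s]\subset y-v$. By \eqref{derive} the guard $\Lambda(s)$ is contained in $\cl(y-v)$, so the move of $v$ is allowed. It leads to another represented configuration, and we can reverse these switches one at a time.
\end{proof}

\begin{lemma}\label{step}
Let $\G$ be adapted, and let $\G'$ be a weak reduction of $\G$.

\smallskip\noindent
{\rm (a)} If $\G$ is standard, then so is $\G'$, and every configuration represented by $\G'$ is represented by $\G$.

\smallskip\noindent
{\rm (b)} Assume that $\G'$ is standard, that $w$ is off in all configurations represented by $\G'$, and that $\G$ has genus at most $g$. Then $\G$ is standard.
\end{lemma}

\begin{proof}
By Remark \ref{facts}, $\G'$ is adapted, its regions subdivide those of $\G$, and only one region of $\G$ is affected. By \eqref{genus}, every region $R$ of $\G$ satisfies
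\begin{equation}\label{split}
\sum_{R'\subset R}e(R')\le e(R),
\end{equation}
where $R'$ runs over regions of $\G'$. Equality holds if the two genera agree.

(a) By \eqref{split} and Lemma \ref{rules}(1), the stops of $\G'$ have excess $1$.

Let $R$ be a battery of $\G$, and let $R'\subset R$ be the battery of $\G'$. The wall of $R$ is outgoing by Lemma \ref{forward}. If the wall of $R'$ were incoming, some product region of $\G'$ inside $R$ would have two outgoing walls. By Lemma \ref{rules}(1) and (2), the left side of \eqref{split} would then be at least $3$. So the wall of $R'$ is outgoing and $e(R')=2$.

By Lemma \ref{rules}(5), each track has a region of $\G'$ of excess at least $2$. By \eqref{split} it lies in the token region of $\G$ and takes up all of its excess. All remaining regions have excess $0$. So $\G'$ is standard.

Now fix a switch $v$, with token regions $R'\subset R$. If $R$ is a tap or a product, then $R'$ lies in the same segment. If $R$ is a gate without an anchor, then $\G$ imposes no condition on $v$.

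There remains the case where $R$ is a gate with inlet $s$ and anchor $c$. If $R'$ is a product in the stack which contains $c$, then it lies in the segment of $c$, as required. Otherwise let $Y\subset R$ be the gate of $\G'$, let $s'$ be its inlet, and let $c'$ be its main wall on the side of $c$. By Remark \ref{stack} and Lemma \ref{forward}, the wall $c'$ is outgoing for $Y$, and in $\G'$ we have $s\preceq s'$ and $c'\preceq c$.

If $s'\prec c'$, then $s\prec c$ in $\G'$, and hence in $\G$ by Remark \ref{facts}(b). This is false, as $c$ is an anchor. So $s'$ does not precede $c'$. By Lemma \ref{rules}(3) we have $e(Y)\ne0$. Hence $Y=R'$, and $c'$ is its anchor. Thus $\G'$ imposes the same condition on $v$ as $\G$ does.

(b) Both genera equal $g$, so equality holds in \eqref{split}. Each region of $\G$ is obtained by merging product regions of $\G'$ with each other and with at most one block. A token region which is a product can be merged only with regions of its own track, or with a stop. The latter does not occur, since the token region of $w$ would then lie over a face labeled $w$. So the excesses of $\G$ are those of a standard GHS.
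\end{proof}

\begin{theorem}\label{simulation}
Let $\mathcal S$ be a switch system with target $w$, and let $x$ be a complete configuration in which $w$ is off. The Heegaard surface $\Sigma(x)$ of the graph manifold $M(\mathcal S)$ is reducible if and only if $w$ can be thrown, starting from $x$.
\end{theorem}

\begin{proof}
Since $M(\mathcal S)$ is irreducible and $g\ge2$, the splitting is reducible if and only if it is stabilized \cite{Wa}. So one direction is Lemma \ref{yes}.

Assume that $w$ cannot be thrown and that $\Sigma(x)$ is stabilized. Weakly reduce $\G(x)$ to a strongly irreducible GHS $\G_0$. By Lemma \ref{step}(a), $\G_0$ is standard and represents only $x$. Destabilize $\Sigma(x)$, and weakly reduce the result to a strongly irreducible GHS $\G_*$ of genus less than $g$.

By Remark \ref{facts}(a), $\G_0$ and $\G_*$ are joined by a sequence of GHSs of genus at most $g$, which passes through $\Sigma(x)$. All faces are $g$-barriers. So by Theorem \ref{bachman}(b) there is such a sequence $\G_0,\G_1,\dots,\G_m=\G_*$ in which all terms are adapted.

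We claim that each $\G_k$ is standard, and that all configurations which it represents can be reached from $x$. Assume this for $\G_k$. Then $w$ is off in these configurations. So $\G_{k+1}$ is standard, by part (a) or part (b) of Lemma \ref{step}. By part (a), $\G_k$ and $\G_{k+1}$ represent a common configuration. Lemma \ref{connected} now gives the claim for $\G_{k+1}$.

In particular $\G_*$ is standard, so it has genus $g$. This is a contradiction.
\end{proof}

\section{Application to decision problems}

We now apply Theorem \ref{simulation}, and compare the outcome with earlier results.

\subsection*{5.A. Application 1: reducibility}

\begin{theorem}\label{hard}
It is PSPACE-hard to decide whether a given Heegaard splitting $M=V\cup_\Sigma W$ of a closed orientable $3$-manifold is reducible. This remains true if $M$ is known to be an irreducible graph manifold and the splitting is known to satisfy $d(V,W)\le 1$.
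\end{theorem}

\begin{proof}
The surface $\Sigma(x)$ has a weak reduction by Remark \ref{facts}(a), so its distance is at most $1$. By Proposition \ref{game} and Theorem \ref{simulation}, it suffices to triangulate the pair $(M(\mathcal S),\Sigma(x))$ in polynomial time.

Let $n$ be the number of switches plus the total size of the guards. The number of blocks, the number of faces and the genus $g$ are all $O(n)$.

Fix a triangulation $\mathcal T$ of $T=\mathbb R^2/\mathbb Z^2$ whose $1$-skeleton contains a figure-eight spine based at $0$. Triangulate gates, taps, batteries and stops once and for all, so that their graphs lie in the $1$-skeleton. We arrange that each face is identified with $\mathcal T$, with base point $0$ and fiber slope $(1,0)$. We do this for each of the finitely many choices of orientations of the faces.

Let $\Phi=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$. Fix a triangulation of $T\times[0,1]$ which restricts to $\mathcal T$ on the bottom and to $\Phi(\mathcal T)$ on the top, and which contains $\{0\}\times[0,1]$ in its $1$-skeleton. Inserting $k$ copies of it at a face changes the gluing map by $\Phi^k$. The map $\Phi$ acts on the Farey graph with positive translation length. So some $k=O(g)$, fixed in advance as a linear function of $g$, gives the required distance $\kappa g$.

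We obtain a triangulation of $M(\mathcal S)$ with $O(n^2)$ tetrahedra which contains $\Gamma$ in its $1$-skeleton. After a bounded number of barycentric subdivisions, the boundary $\Sigma(x)$ of a regular neighborhood of $\Gamma$ is a subcomplex.
\end{proof}

\subsection*{5.B. Application 2: criteria for the distance}

\begin{corollary}\label{certificates}
Computing the Hempel distance of a Heegaard splitting is PSPACE-hard. Unless $\mathrm{NP}=\mathrm{PSPACE}$, neither the property $d(V,W)=0$ nor the property $d(V,W)\ge1$ has certificates of polynomial size which can be checked in polynomial time.
\end{corollary}

\begin{proof}
The first statement follows from Theorem \ref{hard}. Since PSPACE is closed under complements, both properties are PSPACE-hard. If either of them were in NP, then PSPACE would be contained in NP.
\end{proof}

So a sufficient condition for positive distance, such as the one in \cite{LM}, must either miss some irreducible splittings or lack short certificates, unless these two classes coincide.

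\medskip

The closest earlier result is the theorem of Bachman, Derby-Talbot and Sedgwick \cite{BDS} that computing the Heegaard genus is NP-hard. From that paper we have taken the plan of gluing finitely many types of blocks along tori by maps of large distance, and of reading information off the transverse orientations of these tori. Their theorem concerns the existence of a splitting of small genus. It says nothing about the reducibility of a given splitting, since an irreducible splitting need not have minimal genus.

Bachman observed in \cite{Ba2} that the genus two splitting of $T\times[0,1]$ which we use for sources and sinks can make the expression of a Heegaard splitting as an amalgamation non-unique. Our construction is built on this failure of uniqueness. Encoding a computation by constrained reversals of edges is the idea behind the constraint logic of Hearn and Demaine \cite{HD}.

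Theorem \ref{hard} is a lower bound only, and it gives no algorithm. Our manifolds are toroidal and the genus of our splittings is unbounded. We do not know whether reducibility is PSPACE-hard for hyperbolic manifolds, or for splittings of a fixed genus.

\end{document}
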